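\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[body={15.5cm,21cm}, top=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent \textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Polynomial roughness of the two-dimensional KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Kardar--Parisi--Zhang (KPZ) equation in two space dimensions, driven by a Gaussian noise which is white in time and smooth in space. We prove that, at every fixed strength of the noise, the variance of the height at time $t$ exceeds $t^{c_0}$ for all large $t$, where $c_0>0$ is an absolute constant. The main tool is Ehrhard's inequality, applied to the free energy of a directed polymer as a convex function of the noise.
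\end{abstract}

\textbf{MSC-classification}: 60H15, 60K37, 82D60

\section{Introduction}

This paper deals with the long time fluctuations of the KPZ equation in two space dimensions, the dimension of a physical surface. We keep the strength of the noise fixed and show that the surface roughens at least like a power of time.

Kardar, Parisi and Zhang \cite{KPZ} proposed to describe the height of a growing interface by
\begin{align}\label{kpz}
\partial_t h=\frac12\Delta h+\frac12|\nabla h|^2+\beta\,\phi*\dot W,\qquad h(0,\cdot)=0,
\end{align}
where $\dot W$ is a space-time white noise on $\R_+\times\R^d$, $\phi$ is a spatial mollifier and $\beta>0$. For $d=1$ the variance of $h(t,x)$ should be of order $t^{2/3}$, and Bal\'azs et al. \cite{BQS} proved this for the stationary equation without mollifier. For $d\ge3$ and small $\beta$ the fluctuations stay bounded and are Gaussian on large scales (cf. \cite{DGRZ,MU}). The dimension $d=2$ is marginal. Here the variance is expected to grow like a power of $t$ for every $\beta>0$, and simulations give an exponent close to $0.48$ (cf. \cite{KO}). To the best of our knowledge, it has been open whether the exponent is positive, for any value of $\beta$.

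Most rigorous results in dimension two let $\beta$ tend to zero, with $\beta^2\log t$ bounded. The subcritical regime was treated by Chatterjee and Dunlap \cite{CD}, Gu \cite{Gu} and Caravenna et al. \cite{CSZ}, and the critical window was recently reached by Berger et al. \cite{B+}. For fixed $\beta$, Lacoin \cite{La} proved that the lattice directed polymer is always in the very strong disorder regime; see also \cite{BL}. This concerns the growth rate of the free energy and does not give the size of its fluctuations. Logarithmic superdiffusivity is known for the anisotropic KPZ and stochastic Burgers equations \cite{CET,CMT}. Those proofs use an explicit invariant measure, which is not available for \eqref{kpz}.

The classical lower bounds on the variance go back to Wehr and Aizenman \cite{WA} and Newman and Piza \cite{NP}. Suppose that the variance is $t^{2\chi}$ and that the polymer wanders over distances $t^{\xi}$. Their arguments lead to $2\chi\ge1-d\xi$ and $\chi\ge2\xi-1$ (see \cite{Me} for polymers). Together these give $\chi\ge(2-d)/(4+d)$, which is empty for $d=2$.

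Our aim is to get past this borderline. We show in Theorem \ref{main} that there is an absolute constant $c_0>0$ such that, for $d=2$ and every $\beta>0$,
\[
\Var h(t,x)\ge t^{c_0}\quad\text{for all large } t.
\]
The key step resembles the $\theta$-method of Briand and Hu \cite{BH}, as used by Hu, Tang and Wang \cite{HTW} for quadratic $G$-BSDEs. There, convexity bounds the difference $(Y-\theta\bar Y)/(1-\theta)$ of two solutions by a quantity which obeys an a priori estimate. A crude bound thus becomes a bound of order $1-\theta$. We apply convexity to the free energies of two realizations of the noise, with Ehrhard's inequality \cite{Eh} controlling the probabilities (compare \cite{PV}). It shows that if a large upward deviation of the free energy is rare, then so is a small one.

The proof runs as follows. We first prove an a priori estimate: a time window with very high free energy must be rare, since a long polymer could otherwise profit from it. Next, the windows crossed by a long polymer have a higher free energy than typical windows. If the fluctuations grow slowly, convexity shows that this excess is a rare event. Combining such events over many scales, we obtain an event of polynomially small probability which the polymer sees during a positive fraction of its time. This improves the inequality $2\chi\ge1-2\xi$ by a power. Along the way we use the argument of Alexander \cite{Al,AZ} for the convergence of the mean, and a lattice animal estimate in the manner of Martin \cite{Ma}. Related comparisons between random and non-random fluctuations in first passage percolation can be found in \cite{ADH,BSS}.

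Section 2 introduces the polymer and the convexity lemma. Section 3 contains the a priori estimates. In Section 4 we study the noise seen from the polymer and prove the main theorem.

\section{The directed polymer setup}

From now on $d=2$ and $\beta>0$. The function $\phi\ge0$ is smooth, supported in the unit disc and has integral one. We set $\alpha:=\beta^2\|\phi\|_{L^2}^2$. The letters $C,c$ denote positive absolute constants, and $C_\beta$ denotes a constant depending on $(\beta,\phi)$. The meaning of ``large $t$'' may depend on $(\beta,\phi)$. We write $\rho(g)=\int g\,d\rho$, and $\|\cdot\|_2$ for the norm of $L^2(\PP)$. Let $\F_{s,t}$ be the $\sigma$-algebra generated by the noise on $[s,t]\times\R^2$.

Let $\mathbf P$ be the law of a planar Brownian motion $X$ started at $0$, let $\mathbf E$ be its expectation and $p_t$ the heat kernel. Denote by $\mathbf E_{s,x}^{t,y}$ the expectation for the bridge from $(s,x)$ to $(t,y)$. The energy of a path,
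\[
H_{s,t}(X):=\beta\int_s^t\int_{\R^2}\phi(X_r-z)\,W(dr,dz),
\]
is a centered Gaussian variable with variance $\alpha(t-s)$. By the Cole--Hopf transform, the Feynman--Kac formula and time reversal, $h(t,x)$ has the law of $\log\mathbf E[e^{H_{0,t}}]$ (cf. \cite{DGRZ}). By Jensen's inequality, the mean of this variable is superadditive in $t$ and lies in $[0,\alpha t/2]$. Let $\lambda$ be its linear growth rate, and $\gamma:=\alpha/2-\lambda\ge0$. We define
\begin{align*}
&\bar Z_{s,t}(x,y):=\mathbf E_{s,x}^{t,y}\big[e^{H_{s,t}-\lambda(t-s)}\big],\qquad Z_{s,t}(x,y):=p_{t-s}(y-x)\bar Z_{s,t}(x,y),\\
&Z_{s,t}(x):=\int Z_{s,t}(x,y)dy,\qquad F_t:=\log Z_{0,t}(0),\qquad N(t):=-\E[F_t].
\end{align*}
Then $\Var h(t,x)=\Var F_t$. The function $N$ is nonnegative and subadditive, and $N(t)/t\to0$. The kernels $Z_{s,t}(x,y)$ satisfy the Chapman--Kolmogorov equation, and
\begin{align}\label{mom}
\E[Z_{s,t}(x,y)]=e^{\gamma(t-s)}p_{t-s}(y-x),\qquad \E[Z_{0,t}(x)^2]\le e^{2\alpha t}.
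\end{align}

Adding a deterministic function to all paths does not change the joint law of their energies. We refer to the following two consequences as \emph{shear invariance}. First, the law of $\bar Z_{s,t}(x,y)$ depends only on $t-s$. Second, by the Cameron--Martin formula, the law of the field $Z_{0,t}(\cdot)$ does not change if every path receives the extra weight
\[
\exp\big\{p\cdot(X_{r'}-X_r)-|p|^2(r'-r)/2\big\},\qquad p\in\R^2,\ r<r'.
\]

We measure the fluctuations by the two nondecreasing functions
\[
\sigma(t):=\sup_{s\le t}\E[F_s^-],\qquad b(t):=\log(2\pi(1+t))+\sup_{s\le t}\E\big[(\log\bar Z_{0,s}(0,0))^-\big].
\]
The function $b$ is strictly increasing. It is also continuous, as one sees by rescaling the bridge to unit time. The definitions and Jensen's inequality give
\begin{align}\label{basic}
\E[F_t^+]\le\sigma(t)\le b(t),\qquad b(2t)\le2b(t),\qquad \E\big[(\log Z_{0,t}(x,y))^-\big]\le b(t)+\frac{|y-x|^2}{2t}.
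\end{align}
We will often glue independent time windows in the following way. If a random probability measure $\rho$ is independent of a random field $g$, then
\begin{align}\label{glue}
\E\big[(\log\rho(e^g))^-\,\big|\,\rho\big]\le\int\E[g(x)^-]\,\rho(dx).
\end{align}

We call a random variable \emph{convex} if it is a limit in probability of convex functions of finitely many Wiener integrals. For every finite nonzero measure $\nu$ on paths, the variable $G=\log\nu(e^{H_{0,t}})$ is convex, as one sees by projecting the noise on finite-dimensional subspaces. Gaussian concentration gives
\begin{align}\label{conc}
\E\big[e^{a(G-\E[G])}\big]\le e^{a^2\alpha t/2},\qquad a\in\R.
\end{align}

Here is the convexity lemma that we need.

\begin{lemma}\label{theta}
Let $G$ be convex with median $\mu$. Suppose that $\PP(G>B)\le e^{-n}$ for some $B>0$ and $n\ge4$.
\begin{description}
\item[(i)] We have $\|(G-\mu)^-\|_2\le(B-\mu)/\sqrt n$, and for each $\theta\in(0,1)$,
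\[
\PP\Big(\frac{G-\theta\mu}{1-\theta}>B\Big)\le e^{-(1-\theta)^2n/2}.
\]
\item[(ii)] If $\PP(G>-B)>e^{-n/8}$, then $\E[G^-]\le5B$.
\item[(iii)] If $0<\eta B\le\E[G^-]\le B$ and $n\ge144\eta^{-2}$, then $\PP(G>-\eta B/2)\le e^{-\eta^2n/128}$.
\end{description}
\end{lemma}

\begin{proof}
A convex function $g$ on $\R^k$ satisfies
\[
\frac{g(w)-\theta g(\bar w)}{1-\theta}\le g\Big(\frac{w-\theta\bar w}{1-\theta}\Big).
\]
Hence $\{g\le\theta x+(1-\theta)y\}$ contains $\theta\{g\le x\}+(1-\theta)\{g\le y\}$. Let $\Phi$ be the standard normal distribution function and $\PP_k$ the standard Gaussian measure on $\R^k$. Ehrhard's inequality \cite{Eh} states that, for nonempty convex sets $A$ and $A'$,
\[
\Phi^{-1}\big(\PP_k(\theta A+(1-\theta)A')\big)\ge\theta\,\Phi^{-1}(\PP_k(A))+(1-\theta)\,\Phi^{-1}(\PP_k(A')).
\]
It follows that the quantile of $g$ at level $\Phi(r)$ is a convex function of $r$. This property passes to limits in law. Thus $G$ has the law of $q(\mathcal N)$, where $\mathcal N$ is standard normal and $q$ is convex and nondecreasing.

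We have $q(0)=\mu$. Since $1-\Phi(\sqrt n)\ge e^{-n}$, we also have $q(\sqrt n)\le B$. Therefore $q((1-\theta)\sqrt n)\le\theta\mu+(1-\theta)B$, and $q(r)\ge\mu+r(B-\mu)/\sqrt n$ for $r<0$. This proves (i).

In (ii), Assertion (i) with $\theta=1/2$ forces $(\mu+B)/2>-B$. So $\mu>-3B$, and $\E[G^-]\le\mu^-+(B-\mu)/2\le5B$.

In (iii), Markov's inequality gives $\mu\ge-2B$. Then $\eta B\le\mu^-+3B/\sqrt n$, so that $\mu\le-3\eta B/4$. For $1-\theta=\eta/8$ we get $\theta\mu+(1-\theta)B\le-\eta B/2$, and (i) applies.
\end{proof}

\section{A priori estimates on the free energy}

We first bound the probability of a window with high free energy.

\begin{lemma}\label{apriori}
Let $s>0$ and let $m\ge1$ be an integer.
\begin{description}
\item[(i)] If $\PP(\rho(Z_{0,s})\ge e^x)\ge1/m$ for every probability measure $\rho$ on $\R^2$, then $x\le5\sigma(ms)$.
\item[(ii)] $\PP\big(F_s>5\sigma(ms)+\log m\big)\le2/m$.
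\item[(iii)] For each $R>0$, \ $\PP\big(\log\int_{|y|\le R}Z_{0,s}(y)dy>5b(2ms)+R^2/s\big)\le1/m$.
\end{description}
\end{lemma}

\begin{proof}
{\bf 1. Proof of Assertion (i).} Let $x>0$ and $t=ms$. We have $F_{(j+1)s}-F_{js}=\log\rho_j(Z_{js,(j+1)s})$, where $\rho_j(dy)=e^{-F_{js}}Z_{0,js}(0,y)dy$ is $\F_{0,js}$-measurable and $\rho_0=\delta_0$. Using independent uniform variables, we choose events
\[
S_j\subset\{F_{(j+1)s}-F_{js}\ge x\},\qquad 0\le j<m,
\]
which do not depend on the noise after time $(j+1)s$ and have conditional probability exactly $1/m$ given the past. They are independent, so their union has probability at least $1-e^{-1}$. Moreover,
\[
x\mathbf 1_{\bigcup_jS_j}\le F_t^++\sum_j\mathbf 1_{S_j}\big(F_{js}^-+(F_t-F_{(j+1)s})^-\big).
\]
By \eqref{basic} and \eqref{glue}, the right side has mean at most $3\sigma(t)$. This gives (i).

{\bf 2. Proof of Assertion (ii).} Suppose that $\PP(F_s\ge y)\ge2/m$. The $\rho$-measure of $\{Z_{0,s}(\cdot)\ge e^y\}$ has mean at least $2/m$, so it is at least $1/m$ with probability at least $1/m$. Now apply (i) with $x=y-\log m$.

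{\bf 3. Proof of Assertion (iii).} Set $x=5b(2ms)+R^2/s$, $t=(m+1)s$ and
\[
\omega_j=\log\int_{|y|\le R}Z_{js,(j+1)s}(y)dy,\qquad1\le j\le m.
\]
If the assertion fails, we can choose independent events $S_j\subset\{\omega_j>x\}$ of probability $1/m$, each depending only on its own window and an auxiliary variable. Let $\nu_j$ be the probability measure with density $e^{-\omega_j}\mathbf 1_{\{|y|\le R\}}Z_{js,(j+1)s}(y,y')$. By Jensen's inequality,
\[
F_t\ge\omega_j+\int\big(\log Z_{0,js}(0,y)+\log Z_{(j+1)s,t}(y')\big)\,\nu_j(dy,dy').
\]
As in Step 1, we get $(1-e^{-1})x\le3b(t)+R^2/(2s)$, which is a contradiction.
\end{proof}

The next lemma allows us to absorb entropy terms of logarithmic size.

\begin{lemma}\label{log}
There is $\kappa\in(0,1]$, depending on $(\beta,\phi)$, such that $\sigma(t)\ge\kappa\log t$ for all large $t$.
\end{lemma}

\begin{proof}
First suppose that $\gamma>0$. By \eqref{mom} and the Paley--Zygmund inequality,
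\[
\PP\big(\rho(Z_{0,s})\ge e^{\gamma s}/2\big)\ge e^{-2\alpha s}/4
\]
for every $\rho$. Assertion (i) of Lemma \ref{apriori} with $s=(\log t)/(4\alpha)$ gives $5\sigma(t)\ge\gamma s-\log2$ for large $t$.

Now suppose that $\gamma=0$, so that $\E[e^{F_t}]=1$. Since $\sigma\ge N$, we may assume $N(t)\le\log t$. Let $Q$ be the path measure with density $e^{H_{0,t}-\lambda t-F_t}$ with respect to $\mathbf P$, and let $J=\int_1^t|X_r|^2r^{-2}dr$. The quadratic form $J$ has trace $2\log t$, and its eigenvalues are at most $4$ by Hardy's inequality. Hence $\mathbf E[e^{J/16}]\le t^{1/4}$. Applying Jensen's inequality twice, we get
\[
\E[Q(J)]\le16\big(\log\mathbf E[e^{J/16}]+N(t)\big)\le20\log t.
\]
Consequently $\int_1^t\E[Q(|X_r|^2\le40r)]\,r^{-1}dr\ge\frac12\log t$.

Let $F'_t$ be the free energy for the noise $\dot W+g$, where $g(r,z)=ar^{-1}\mathbf 1_{\{1\le r\le t,\ |z|\le8\sqrt r\}}$ and $a>0$. By Jensen's inequality under $Q$,
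\[
\E[F'_t]\ge-N(t)+\tfrac12\beta a\log t.
\]
The shifted noise has relative entropy $\frac12\|g\|_{L^2}^2=32\pi a^2\log t$. As $\E[e^{F_t}]=1$, the entropy inequality gives $\E[F'_t]\le32\pi a^2\log t$. Taking $a=\beta/(128\pi)$, we obtain $N(t)\ge c\beta^2\log t$.
\end{proof}

Our first use of the convexity lemma shows that $b$ can increase only where $\sigma$ is large.

\begin{lemma}\label{rec}
There is an absolute integer $C_1$ such that, whenever $K\ge2$ and $0<s'\le s\le Ks'$,
\[
b(s)\le b(s')+C_1\big(\sigma(K^{C_1}s)+\log K\big).
\]
\end{lemma}

\begin{proof}
Put $S=\sigma(K^{C_2}s)+\log K$, with $C_2$ to be chosen, and fix $0<u\le s-s'$. By shear invariance, $\log\int Z_{0,u}(0,y)e^{p\cdot y}dy$ has the law of $F_u+u|p|^2/2$. Consider the four vectors $p$ of length $\sqrt{S/s}$ along the axes. By Markov's inequality, with probability at least $1/2$ the four variables are at most $10.5\,S$ and $F_u\ge-10S$. On this event,
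\[
\int_{|y|_\infty\le24\sqrt{sS}}Z_{0,u}(0,y)dy\ge e^{-10S}-4e^{-13.5S}\ge\tfrac12e^{-10S}.
\]
Cover this region by $CK$ squares of side $\sqrt{s'S}$. For one of them, say $D$, the convex variable $G=\log\int_DZ_{0,u}(0,y)dy$ satisfies $\PP(G>-CS)\ge c/K$.

Take $n=8\log(2K/c)$ and $m=\lceil2e^n\rceil$, and choose $C_2$ so that $m\le K^{C_2}$. Since $G\le F_u$, Assertion (ii) of Lemma \ref{apriori} gives $\PP(G>CS)\le e^{-n}$. Then Assertion (ii) of Lemma \ref{theta} yields $\E[G^-]\le CS$.

Let $w$ be the center of $D$. For $y\in D$ we have $p_{s'}(w-y)\ge e^{-S}p_{u+s'}(w)$. Thus
\[
\bar Z_{0,u+s'}(0,w)\ge e^{-S}\int_DZ_{0,u}(0,y)\bar Z_{u,u+s'}(y,w)dy.
\]
By \eqref{glue} and shear invariance,
\[
\E\big[(\log\bar Z_{0,u+s'}(0,0))^-\big]\le\E\big[(\log\bar Z_{0,s'}(0,0))^-\big]+CS.
\]
The logarithmic terms in $b(s)$ and $b(s')$ differ by at most $\log K$, and the lemma follows.
\end{proof}

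\section{Polynomial growth of the variance}

In this section $T$ is large, and
\[
T_0:=T^{1/100},\qquad T_1:=T^{1/10},\qquad v:=(1+\Var F_T)^{1/2}\le C_\beta\sqrt T.
\]
The polymer measure $Q$ has density $e^{H_{0,T}-\lambda T-F_T}$ with respect to $\mathbf P$. After time $T$ the path is thus a free Brownian motion. The density has finite moments of all orders under $\PP\otimes\mathbf P$, so the variables averaged below are integrable.

Let $\Q$ be the joint law of the noise, a path $X$ sampled from $Q$, an independent time $\tau$ uniform on $[0,T]$, and an independent point $U$ with density $\phi$. We write $\Q[\,\cdot\,]$ for the expectation. The \emph{noise seen from the polymer}, denoted by $\widetilde W$, is $W$ with its origin moved to $(\tau,X_\tau-U)$. Its law is absolutely continuous with respect to $\PP$.

Our first lemma says that $v$ is large if $\widetilde W$ is very different from $W$.

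\begin{lemma}\label{var}
For $0\le r<r'$, we have $\Q[|X_{r'}-X_r|^3]\le C((r'-r)v)^{3/2}$. For $a\ge1$, the event $\Omega_a:=\{\sup_{r\le T}|X_r|\le a\sqrt{Tv}\}$ satisfies $\Q(\Omega_a^c)\le Ca^{-3}$. Moreover, for every $\F_{0,\infty}$-measurable $f\ge0$,
\begin{align}\label{key}
\Q\big[f(\widetilde W)\mathbf 1_{\Omega_a}\big]\le C_\beta\,a\,v^{3/2}\|f\|_2.
\end{align}
\end{lemma}

\begin{proof}
Let $e$ be a unit vector, $x>0$ and $t=r'-r$. Shear invariance with $p=xe/t$ gives
\[
Q\big(e\cdot(X_{r'}-X_r)\ge x\big)\le\exp\{F_T'-F_T-x^2/(2t)\},
\]
where $F'_T$ has the law of $F_T$. By Chebyshev's inequality,
\[
\Q\big(e\cdot(X_{r'}-X_r)\ge x\big)\le\PP\big(F'_T-F_T\ge x^2/(4t)\big)+e^{-x^2/(4t)}\le Cv^2t^2x^{-4}.
\]
This proves the moment bound. The bound on $\Q(\Omega_a^c)$ follows from Kolmogorov's criterion.

The Malliavin derivative of $F_T$ at $(r,z)$ is $\beta Q(\phi(X_r-z))$. The Clark--Ocone formula (cf. \cite{Nu}), used in reversed time, gives
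\[
\Var F_T=\beta^2\int_0^T\int\big\|\E\big[Q(\phi(X_r-z))\,\big|\,\F_{r,\infty}\big]\big\|_2^2\,dz\,dr.
\]
Let $f_{r,z}$ be the value of $f$ at the noise with origin $(r,z)$. It is $\F_{r,\infty}$-measurable. With $R=1+a\sqrt{Tv}$, the Cauchy--Schwarz inequality bounds the left side of \eqref{key} by
\[
\frac1T\int_0^T\int_{|z|\le R}\E\big[Q(\phi(X_r-z))f_{r,z}\big]dz\,dr\le\frac{v}{\beta T}\,(\pi R^2T)^{1/2}\|f\|_2,
\]
which is the desired estimate.
\end{proof}

We next study a window of length $s$ which begins at time $s'$ after $\tau$. Let $1\le s,s'\le T^{1/9}$. For $\epsilon\in\{0,1\}$, set
\[
\Gamma^\epsilon_u(x):=\log\int Z_{u,u+s}(x,y)e^{\epsilon|y-x|^2/(4s)}dy,\qquad \Gamma^\epsilon:=\Gamma^\epsilon_{\tau+s'}(X_{\tau+s'}),\qquad D_u:=X_{u+s}-X_u.
\]
Thus $\Gamma^0$ is the free energy of the window, starting from the position of the polymer. We compare it with the following function of the noise:
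\[
G_{s',s'+s}:=\E[F_{s'+s}\,|\,\F_{s',s'+s}].
\]

\begin{lemma}\label{reward}
With the above notation, the following assertions hold.
\begin{description}
\item[(i)] The negative part of $\frac1T\int_{s'}^{T+s'}\big(\Gamma_u^\epsilon(X_u)-\frac{\epsilon}{4s}|D_u|^2\big)du$ has $\Q$-mean at most $1$.
\item[(ii)] $\Q\big[(\Gamma^0-G_{s',s'+s}(\widetilde W))^+\big]\le b(s')+\Q[|X_{\tau+s'}-X_\tau|^2]/s'+C_\beta$. For $s'=1$, the right side is at most $C_\beta$.
\end{description}
\end{lemma}

\begin{proof}
{\bf 1. Proof of Assertion (i).} Fix $u_0\in[s',s'+s)$. Put $u_j=u_0+js$, and let $m$ be the first index with $u_m\ge T+s'$. By successive conditioning,
\[
\exp\Big\{H_{0,u_m}-\lambda u_m-F_{u_0}-\sum_{j<m}\Big(\Gamma^\epsilon_{u_j}(X_{u_j})-\frac{\epsilon}{4s}|D_{u_j}|^2\Big)\Big\}
\]
is a probability density with respect to $\mathbf P$. Denote its ratio to $dQ/d\mathbf P$ by $e^\zeta$, so that $\Q[e^\zeta]=1$. Then
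\[
\sum_{j<m}\Big(\Gamma^\epsilon_{u_j}(X_{u_j})-\frac{\epsilon}{4s}|D_{u_j}|^2\Big)=F_T-F_{u_0}+H_{T,u_m}-\lambda(u_m-T)-\zeta.
\]
Under $\Q$, the variable $H_{T,u_m}$ is centered Gaussian with variance at most $2\alpha T^{1/9}$. By \eqref{conc} and Lemma \ref{alex} in the Appendix, the negative part of the right side has mean at most $T^{2/3}$. It remains to integrate over $u_0$ and divide by $T$.

{\bf 2. Proof of Assertion (ii).} For $u\ge1$, let $q_u$ be the density of $X_u$ under $Q$ given the path up to time $u-1$, and put $k_u=p_1(\cdot-X_{u-1})$. Let $e_u$ be the $\Q$-mean of the relative entropy of $q_u$ with respect to $k_u$. By the chain rule and Jensen's inequality,
\begin{align}\label{ent}
\int_1^\infty e_u\,du\le\E\Big[Q\Big(\log\frac{dQ}{d\mathbf P}\Big)\Big]\le\E\big[\log\mathbf E[e^{2H_{0,T}}]-2\log\mathbf E[e^{H_{0,T}}]\big]\le2\alpha T.
\end{align}
In particular, the entropy inequality gives $\Q[|X_{\tau+1}-X_\tau|^2]\le C_\beta$.

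Take $u=\tau+s'$. Let $g$ be any field which depends only on the noise, $\tau$, $U$ and the path up to time $u-1$. Given these data, $(e^gk_u/q_u)(X_u)$ has mean $\int k_ue^g$. Also $\Q[\log^+(q_u/k_u)(X_u)]\le2\alpha+1$ by \eqref{ent}. Hence
\begin{align}\label{smooth}
\Q\Big[\Big(g(X_u)-\log\int k_u(y)e^{g(y)}dy\Big)^+\Big]\le C_\beta.
\end{align}
On the other hand, Jensen's inequality and shear invariance yield
\[
G_{s',s'+s}\ge\log\int e^{-|y|^2/(2s')}Z_{s',s'+s}(y)dy-b(s').
\]
Since $k_u\le1$, Assertion (ii) follows from \eqref{smooth} with $g(y)=\Gamma^0_u(y)-|y-X_\tau+U|^2/(2s')$.
\end{proof}

At scales beyond which $b$ grows slowly, we can also bound the wandering of the path and the upper tail of $\Gamma^0$.

\begin{lemma}\label{animal}
Let $1\le s,s'\le T_0$, and let $B\ge1$ exceed a constant depending on $(\beta,\phi)$. Assume that
\begin{align}\label{slow}
b(t)\le B\,(1\vee (t/s))^{1/5}\quad\text{for all } t\le T_1.
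\end{align}
Then $\|F_s^+\|_2\le CB$ and $\Q[|X_{\tau+s}-X_\tau|^2]\le CsB$. Moreover, for each $y\ge0$,
\[
\Q\big[(\Gamma^0-yB)^+\big]\le CB(1+y)^{-1/3}+C_\beta.
\]
\end{lemma}

\begin{proof}
{\bf 1. Tail estimates.} Put $\ell=\sqrt{sB}$ and $I_z=\ell(z+[-\frac12,\frac12)^2)$ for $z\in\Z^2$. Let $\omega=\log\int_{I_0}Z_{0,s}(x)dx$. We claim that
\[
\PP(F_s>xB)+\PP(\omega>xB)\le Cx^{-5},\qquad x\ge1.
\]
For $x\le T_0^{9/5}$, this follows from \eqref{slow} and Assertions (ii) and (iii) of Lemma \ref{apriori} with $m$ of order $x^5$, since $\log m\le b(ms)$. For larger $x$, it follows from \eqref{mom} and Markov's inequality. In particular $\|F_s^+\|_2\le CB$.

Next, set $\omega_u^*(z)=\log\int_{I_z}e^{\Gamma^1_u(x)}dx$. With $p_k=k\sqrt{B/s}$, we have for all $w\in\R^2$
\[
e^{|w|^2/(4s)}\le e^B\sum_{k\in\Z^2}e^{p_k\cdot w-s|p_k|^2}.
\]
By shear invariance, $e^{\omega_u^*(z)}\le e^B\sum_ke^{\omega_k-B|k|^2/2}$, where each $\omega_k$ has the law of $\omega$. A union bound over the events $\{\omega_k>B(x+|k|^2/4)\}$ gives
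\[
\pi(x):=\PP(\omega_u^*(z)>xB)\le C(1+x)^{-4},\qquad x\ge0.
\]

{\bf 2. Lattice animals.} Let $u_0,\dots,u_m$ be as in the proof of Lemma \ref{reward}. For a sequence $(z_j)_{0\le j<m}$ in $\Z^2$, define its length by $\Lambda=m+\sum_j|z_j-z_{j-1}|_1$, with $z_{-1}=0$. Let
\[
M_x:=\sup_{(z_j)}\ \Lambda^{-1}\,\#\{j:\omega^*_{u_j}(z_j)>xB\}\le1.
\]
Suppose that $M_x>\varepsilon$. Then, for some $k\ge1$, there are $k$ points $(j,z)$ with increasing $j$ and $\omega^*_{u_j}(z)>xB$, which form a chain from $(-1,0)$ of $\ell^1$-length at most $k/\varepsilon$. The number of such chains is at most
\[
e^k\Big(\sum_{w\in\Z^3}e^{-\varepsilon|w|_1}\Big)^k\le(C\varepsilon^{-3})^k.
\]
Different windows are independent. Summing over $k$, we get $\PP(M_x>\varepsilon)\le C\pi(x)\varepsilon^{-3}$, and so $\|M_x\|_2\le C(1+x)^{-4/3}$. For every sequence and every $y\ge0$, we then have
\begin{align}\label{greedy}
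\sum_j\big(\omega^*_{u_j}(z_j)-yB\big)^+\le B\Lambda\int_y^\infty M_x\,dx,\qquad\Big\|\int_y^\infty M_x\,dx\Big\|_2\le C(1+y)^{-1/3}.
\end{align}

{\bf 3. The polymer path.} Let $z(x)$ be the index of the square containing $x$, and take $z_j=z(X_{u_j})$. Put $\Theta=\Q[|D_{\tau+s'}|^2]/(sB)<\infty$. We have $m\le2T/s$ and
\[
\Lambda^2\le C\Big(m^2+m\ell^{-2}\sum_{j<m}|D_{u_j}|^2+|X_{u_0}|^2\Big).
\]
By Lemma \ref{var}, $\Q[|X_{u_0}|^2]\le CT_0v\le(T/s)^2$. So the average of $\Q[\Lambda^2]$ over $u_0$ is at most $C(T/s)^2(1+\Theta)$.

Apply \eqref{smooth} to $g(x)=\Gamma^1_u(x)-\omega_u^*(z(x))$, for which $\int k_ue^g\le\sum_z\sup_{I_z}k_u\le C$. Together with \eqref{greedy}, averaged over $u_0$, this gives
\begin{align}\label{ui}
\Q\big[(\Gamma^1-yB)^+\big]\le CB(1+y)^{-1/3}\sqrt{1+\Theta}+C_\beta.
\end{align}
By Assertion (i) of Lemma \ref{reward}, $B\Theta/4\le\Q[\Gamma^1]+1$. Hence \eqref{ui} with $y=0$ shows that $\Theta\le C$. Since $\Gamma^0\le\Gamma^1$, the last assertion follows from \eqref{ui}. Finally, Lemma \ref{var} gives $\Q[|D_\tau|^2]\le sB\Theta+Css'v/T\le CsB$.
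\end{proof}

We can now state and prove the main result.

\begin{theorem}\label{main}
There is an absolute constant $c_0>0$ with the following property. For $d=2$, every $\beta>0$ and every mollifier $\phi$ as above, there is $T_*<\infty$ such that the solution of \eqref{kpz} satisfies
\[
\Var h(T,x)\ge T^{c_0}\quad\text{for all } T\ge T_*\text{ and } x\in\R^2.
\]
\end{theorem}

\begin{proof}
In Steps 1--3, the constants $C,c$ may depend on the number $\kappa$ of Lemma \ref{log}, but not otherwise on $(\beta,\phi)$. We show there that $v\ge T^c$ for large $T$. We distinguish two cases according to whether $b(T_1)\le T^\delta$, where $\delta>0$ is a small constant. In Step 4 we remove the dependence on $\kappa$.

\smallskip
{\bf 1. Slow growth: the choice of scales.} Assume that $b(T_1)\le T^\delta$, and put $L=\log T_0$. Let $A$ be a large constant, and let $j_*$ be a large integer which depends on $(\beta,\phi)$ but not on $T$. Define $t_j$ by $b(t_j)=2^j$. For $j\ge j_*-1$ with $t_j<T_0$, set
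\[
n_j:=\log\frac{t_{j+1}\wedge T_0}{t_j},\qquad s_j^*:=t_je^{n_j/4},\qquad B_j:=12\cdot2^j.
\]
Call $x\in[0,L]$ \emph{steep} if $b(e^y)>e^{(y-x)/5}b(e^x)$ for some $y\in(x,10L]$. By the rising sun lemma, the steep points have measure at most $5\log b(T_1)\le500\delta L$.

Call $j\ge j_*$ \emph{regular} if $n_j\ge n_{j-1}/4$, $n_j\ge A$, and the interval $[\log s^*_j,\log t_j+n_j]$ contains a point which is not steep. The sums of $n_j$ over the indices which violate these three conditions are at most $L/4$, $150A\delta L$ and $700\delta L$, respectively. We will choose $\delta$ after $A$, with $(150A+700)\delta\le1/8$. Then, for large $T$,
\begin{align}\label{total}
\sum_{j\text{ regular}}n_j\ge L/2.
\end{align}

Let $j$ be regular. The third condition implies that \eqref{slow} holds with $B=B_j$ for every $s\le s_j^*$. Next, put $k_0=16C_1$ and $K=e^{4n_j/k_0}$, so that $K\ge2$ when $A\ge k_0$. We have $t_j/t_{j-1}\le K^{k_0}$ and $K^{C_1}t_j=s_j^*$. Applying Lemma \ref{rec} $k_0$ times, and then Lemma \ref{log}, we get
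\[
2^{j-1}\le k_0C_1\big(\sigma(s_j^*)+\log s_j^*\big)\le C\sigma(s_j^*).
\]
So there are a constant $\eta>0$, independent of $A$, and a time $s_j\le s_j^*$ such that
\begin{align}\label{sj}
\eta B_j\le\E[F_{s_j}^-]\le b(s_j)\le b(2s_j)\le B_j.
\end{align}

{\bf 2. Slow growth: the convexity lemma.} Assertion (ii) of Lemma \ref{apriori} with $m=\lfloor e^{3n_j/4}\rfloor$ gives the a priori estimate
\[
\PP(F_{s_j}>B_j)\le2/m\le e^{-n_j/2}.
\]
For large $A$, Assertion (iii) of Lemma \ref{theta} and \eqref{sj} improve this to
\[
\PP(F_{s_j}>-\eta B_j/2)\le e^{-\eta^2n_j/256}.
\]
Since $\|F_{s_j}^+\|_2\le CB_j$ by Lemma \ref{animal}, we obtain
\begin{align}\label{thin}
\E\big[(F_{s_j}+\eta B_j/2)^+\big]\le CB_je^{-\eta^2n_j/512}.
\end{align}

Let $j_0$ be a large integer constant. By \eqref{total}, the set $\mathcal J$ of regular indices in some residue class modulo $j_0$ satisfies
\[
n:=\sum_{j\in\mathcal J}n_j\ge L/(2j_0).
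\]
For $j\in\mathcal J$, let $s'_j=s_i$ if $i$ is the predecessor of $j$ in $\mathcal J$, and let $s'_j=1$ if $j$ is the first element. By \eqref{sj}, we have $s_j\ge2s'_j\ge2$ when $j_0$ and $j_*$ are large. Consider the events
\[
E_j:=\{G_{s'_j,s_j}\ge-\eta B_j/4\},\qquad j\in\mathcal J.
\]
They depend on disjoint time windows, so they are independent under $\PP$. Put $c_1=\eta^2/1024$. By \eqref{thin} and the inequalities of Jensen and Markov, for large $A$,
\begin{align}\label{rare}
\PP(E_j)\le e^{-c_1n_j}.
\end{align}

We now show that these events are not rare for the polymer. Use Lemmas \ref{reward} and \ref{animal} with $s'=s_j'$ and $s=s_j-s'_j$. For each $y\ge0$,
\[
-1\le\Q[\Gamma^0]\le-\frac{\eta B_j}8+(y+1)B_j\,\Q\Big(\Gamma^0\ge-\frac{\eta B_j}8\Big)+CB_j(1+y)^{-1/3}+C_\beta.
\]
Taking for $y$ a large constant, and $j_*$ large, we find $c_2>0$ depending only on $\eta$ such that
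\[
\Q(\Gamma^0\ge-\eta B_j/8)\ge4c_2.
\]
By Assertion (ii) of Lemma \ref{reward}, and Lemma \ref{animal} at the predecessor of $j$ if there is one,
\[
\Q\big[(\Gamma^0-G_{s'_j,s_j}(\widetilde W))^+\big]\le C2^{-j_0}B_j+C_\beta.
\]
We fix $j_0$ and $j_*$ so large that the right side is at most $c_2\eta B_j/4$. Markov's inequality then gives
\begin{align}\label{often}
\Q(\widetilde W\in E_j)\ge2c_2.
\end{align}

Let $E=\{\sum_{j\in\mathcal J}n_j\mathbf 1_{E_j}\ge c_2n\}$. From \eqref{often} we get $\Q(\widetilde W\in E)\ge c_2$. On the other hand, $\mathcal J$ has at most $n/A$ elements. If $A\ge2/(c_1c_2)$, independence and \eqref{rare} yield
\[
\PP(E)\le e^{-c_1c_2n}\prod_{j\in\mathcal J}\E\big[e^{c_1n_j\mathbf 1_{E_j}}\big]\le e^{-c_1c_2n}2^{n/A}\le e^{-c_1c_2n/2}\le T^{-c}.
\]
This fixes $A$, and then $\delta$. Apply \eqref{key} to $f=\mathbf 1_E$, with a constant $a$ such that $\Q(\Omega_a^c)\le c_2/2$. We obtain $c_2/2\le C_\beta v^{3/2}\PP(E)^{1/2}$. Thus $v\ge T^c$ for large $T$.

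\smallskip
{\bf 3. Rapid growth.} Assume now that $b(T_1)>T^\delta$. We may also assume that $v\le T^{\delta/2}$. Let $t$ be the largest number of the form $2^{-k}T_1\ge2$, $k\ge0$, with $b(t)\ge2^\delta b(t/2)$. It exists, since otherwise $b(T_1)\le T_1^\delta b(2)<T^\delta$. By maximality, $b(t)\ge T_1^{-\delta}b(T_1)\ge T^{9\delta/10}$.

Lemma \ref{rec} with $K=2$ gives $\sigma(Ct)\ge c\,b(t)$. Choose $s\le Ct$ with $\E[F_s^-]\ge c\,b(t)$, and put $B_0=b(3s)$. Then $2\le s\le T^{1/9}$, and by \eqref{basic},
\begin{align}\label{B0}
cT^{9\delta/10}\le\E[F_s^-]\le B_0\le C\,\E[F_s^-].
\end{align}
In particular $v/B_0\to0$ as $T\to\infty$. In this case the a priori estimate comes from the smallness of $v$. We claim that
\begin{align}\label{claim}
\|(F_s-16B_0)^+\|_2^2\le3v^2.
\end{align}

Let $R^2=sB_0$ and $M=\log\int_{|y|\le R}Z_{2s+1,T}(y)dy$. By Lemma \ref{var}, with probability $1-o(1)$ we have $Q(|X_{2s+1}|\le R)\ge1/2$, that is,
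\[
e^{F_T}\le2\int\int_{|y|\le R}Z_{0,2s}(0,x)Z_{2s,2s+1}(x,y)Z_{2s+1,T}(y)\,dy\,dx.
\]
By \eqref{mom}, the average of the right side over the noise in $[2s,2s+1]$ is at most $2e^{\gamma+F_{2s}+M}$. Hence, with probability $1-o(1)$,
\[
\E[F_T]-B_0\le F_T\le F_{2s}+M+B_0.
\]
By \eqref{basic}, \eqref{glue} and Markov's inequality, each of the events $\{F_{2s}\le5B_0\}$ and $\{\log Z_{s,T}(0)\ge M-8B_0\}$ has probability at least $4/5$. By stationarity, we conclude that
\[
\PP\big(\log Z_{s,T}(x)\ge\E[F_T]-15B_0\big)\ge1/2,\qquad x\in\R^2.
\]
Consider the set of points $x$ at which this event occurs, and its measure under $e^{-F_s}Z_{0,s}(0,x)dx$. Given $\F_{0,s}$, this measure has mean at least $1/2$, so it is at least $1/4$ with probability at least $1/3$. When that happens, $F_T-\E[F_T]\ge F_s-16B_0$. This proves \eqref{claim}.

Put $B=17B_0$. By \eqref{B0} and \eqref{claim}, we have $\PP(F_s>B)\le T^{-\delta/2}$ and $\eta'B\le\E[F_s^-]\le B$ for a constant $\eta'>0$. Assertion (iii) of Lemma \ref{theta} gives $\PP(F_s>-\eta'B/2)\le T^{-c}$. By Jensen's inequality, $f:=(G_{1,s}+\eta'B/2)^+$ therefore satisfies
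\[
\|f\|_2\le2B\,\PP(F_s>-\eta'B/2)^{1/2}+\|(F_s-B)^+\|_2\le CBT^{-c}.
\]
Choose a constant $a$ with $\Q(\Omega_a)\ge1/2$. The event $\Omega_a$ does not depend on $\tau$. So Lemma \ref{reward}, with $s'=1$ and window length $s-1$, gives
\[
\Q\big[f(\widetilde W)\mathbf 1_{\Omega_a}\big]\ge\frac{\eta'B}4+\Q\big[\Gamma^0\mathbf 1_{\Omega_a}\big]-C_\beta\ge\frac{\eta'B}4-C_\beta.
\]
By \eqref{key}, we again obtain $v\ge T^c$ for large $T$.

\smallskip
{\bf 4. The exponent is absolute.} Let $m=\lceil T^4\rceil$ and $B=5\sigma(mT)+\log m$. By Lemma \ref{apriori}, $\PP(F_T>B)\le2T^{-4}$. Together with \eqref{conc}, this gives $\|F_T^+\|_2\le B+1$. The median of $F_T$ is at least $-2B$, so Assertion (i) of Lemma \ref{theta} gives $\|F_T^-\|_2\le4B$. By Steps 1--3, $\sigma$ therefore grows at least like a power of time. In particular, Lemma \ref{log} holds with $\kappa=1$. Repeating Steps 1--3 with $\kappa=1$, we get an exponent which does not depend on $(\beta,\phi)$. Since $\Var h(T,x)=v^2-1$, the theorem follows.
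\end{proof}

\begin{remark}
{\upshape The exponent $c_0$ given by the proof is very small, and we make no claim about its true value. The dimension is essential in two places. One is the case $\gamma=0$ of Lemma \ref{log}. The other is \eqref{key}, where the area of a disc of radius $\sqrt{Tv}$ cancels the factor $T$. The proof uses the Gaussian law of the noise and shear invariance, so it does not cover lattice polymers.}
\end{remark}

\appendix
\section{Appendix}

For completeness, we prove the rate of convergence of the mean used in Lemma \ref{reward}. Bounds of this type are due to Alexander \cite{Al}; see \cite{AZ} for lattice polymers.

\begin{lemma}\label{alex}
We have $N(t)\le C_\beta\sqrt t\log t$ for large $t$.
\end{lemma}

\begin{proof}
By Jensen's inequality, $|N(t+1)-N(t)|\le C_\beta$. Let $I_z$, $z\in\Z^2$, be the unit square centered at $z$, and let $g=\log\int_{I_0}Z_{0,t}(x)dx$. Gluing a window of unit length in front, as in \eqref{glue}, we get $\E[g]\le-N(t+1)+C_\beta$.

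Take $a=t^{-1/2}$. By \eqref{conc}, both $\E[e^{ag}]$ and $\E[e^{aF_t}]$ are at most $C_\beta e^{-aN(t)}$. In $Z_{0,2t+1}(0)^a$, we average over the noise in $[t,t+1]$ by Jensen's inequality and \eqref{mom}. We then split the positions at times $t$ and $t+1$ into unit squares, and use the subadditivity of $x\mapsto x^a$. This gives
\[
e^{-aN(2t+1)}\le\E[Z_{0,2t+1}(0)^a]\le C_\beta\sum_{z,z'}e^{-a|z-z'|^2/4}\,\E\Big[\Big(\int_{I_z}Z_{0,t}(0,y)dy\Big)^a\Big]\,\E[e^{ag}].
\]
For $|z|\le t^2$, the middle expectation is at most $\E[e^{aF_t}]$. For $|z|>t^2$, it is at most $e^{a\gamma t-a|z|^2/(4t)}$. The sum of the latter terms is at most $e^{-t^2}\le e^{-aN(t)}$. Hence $e^{-aN(2t+1)}\le C_\beta t^5e^{-2aN(t)}$, and so
\[
\frac{N(t)}t\le\frac{N(2t)}{2t}+C_\beta\frac{\log t}{\sqrt t}.
\]
We iterate this inequality and use $N(t)/t\to0$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Al} K. S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, Ann. Probab. 25 (1997).

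\bibitem{AZ} K. S. Alexander, N. Zygouras, Subgaussian concentration and rates of convergence in directed polymers, Electron. J. Probab. 18 (2013).

\bibitem{ADH} A. Auffinger, M. Damron, J. Hanson, Rate of convergence of the mean for sub-additive ergodic sequences, Adv. Math. 285 (2015).

\bibitem{BQS} M. Bal\'azs, J. Quastel, T. Sepp\"al\"ainen, Fluctuation exponent of the KPZ/stochastic Burgers equation, J. Amer. Math. Soc. 24 (2011).

\bibitem{BSS} R. Basu, V. Sidoravicius, A. Sly, Rotationally invariant first passage percolation: concentration and scaling relations, preprint (2023).

\bibitem{B+} Q. Berger, F. Caravenna, J. Clark, A. Dunlap, Y. Gu, Z. Liu, S. Nakajima, R. Sun, L.-C. Tsai, Z. Xie, N. Zygouras, The critical 2D KPZ process, arXiv:2610.31614 (2026).

\bibitem{BL} Q. Berger, H. Lacoin, The high-temperature behavior for the directed polymer in dimension $1+2$, Ann. Inst. Henri Poincar\'e Probab. Stat. 53 (2017).

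\bibitem{BH} P. Briand, Y. Hu, Quadratic BSDEs with convex generators and unbounded terminal conditions, Probab. Theory Related Fields 141 (2008).

\bibitem{CET} G. Cannizzaro, D. Erhard, F. Toninelli, The stationary AKPZ equation: logarithmic superdiffusivity, Comm. Pure Appl. Math. 76 (2023).

\bibitem{CMT} G. Cannizzaro, Q. Moulard, F. Toninelli, Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension, arXiv:2501.00344.

\bibitem{CSZ} F. Caravenna, R. Sun, N. Zygouras, The two-dimensional KPZ equation in the entire subcritical regime, Ann. Probab. 48 (2020).

\bibitem{CD} S. Chatterjee, A. Dunlap, Constructing a solution of the $(2+1)$-dimensional KPZ equation, Ann. Probab. 48 (2020).

\bibitem{DGRZ} A. Dunlap, Y. Gu, L. Ryzhik, O. Zeitouni, Fluctuations of the solutions to the KPZ equation in dimensions three and higher, Probab. Theory Related Fields 176 (2020).

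\bibitem{Eh} A. Ehrhard, Sym\'etrisation dans l'espace de Gauss, Math. Scand. 53 (1983).

\bibitem{Gu} Y. Gu, Gaussian fluctuations from the 2D KPZ equation, Stoch. Partial Differ. Equ. Anal. Comput. 8 (2020).

\bibitem{HTW} Y. Hu, S. Tang, F. Wang, Quadratic $G$-BSDEs with convex generators and unbounded terminal conditions, Stochastic Process. Appl. 153 (2022).

\bibitem{KPZ} M. Kardar, G. Parisi, Y.-C. Zhang, Dynamic scaling of growing interfaces, Phys. Rev. Lett. 56 (1986).

\bibitem{KO} J. Kelling, G. \'Odor, Extremely large-scale simulation of a Kardar--Parisi--Zhang model using graphics cards, Phys. Rev. E 84 (2011).

\bibitem{La} H. Lacoin, New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$, Comm. Math. Phys. 294 (2010).

\bibitem{MU} J. Magnen, J. Unterberger, The scaling limit of the KPZ equation in space dimension 3 and higher, J. Stat. Phys. 171 (2018).

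\bibitem{Ma} J. B. Martin, Linear growth for greedy lattice animals, Stochastic Process. Appl. 98 (2002).

\bibitem{Me} O. Mejane, Upper bound of a volume exponent for directed polymers in a random environment, Ann. Inst. Henri Poincar\'e Probab. Stat. 40 (2004).

\bibitem{NP} C. M. Newman, M. S. T. Piza, Divergence of shape fluctuations in two dimensions, Ann. Probab. 23 (1995).

\bibitem{Nu} D. Nualart, The Malliavin Calculus and Related Topics, 2nd ed., Springer, 2006.

\bibitem{PV} G. Paouris, P. Valettas, A Gaussian small deviation inequality for convex functions, Ann. Probab. 46 (2018).

\bibitem{WA} J. Wehr, M. Aizenman, Fluctuations of extensive functions of quenched random couplings, J. Stat. Phys. 60 (1990).

\end{thebibliography}

\end{document}
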